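\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}^n}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Hit}{\mathsf{Hit}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fav}{Fav}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
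\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Quantitative projection theorem along a curve]{Quantitative Besicovitch--Federer projection theorem along a curve of directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Besicovitch--Federer theorem, a purely $n$-unrectifiable subset of $\R^d$ with finite $\HH$-measure has null projection to almost every $n$-plane. We prove a quantitative form of this theorem in which the Grassmannian is replaced by a one-parameter family, the osculating $n$-planes $V_\theta$ of a non-degenerate curve. If $E$ is AD-regular and its projections to the planes $V_\theta$ are large on average, then a big piece of $E$ lies on a Lipschitz graph. More precisely, for most $\theta$, boundedly many Lipschitz graphs over $V_\theta$ cover $E$ up to a set with small projection.

The result holds for all $1\le n<d$, it does not need upper regularity, and $\theta$ may be confined to a Cantor set.
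\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Besicovitch--Federer projection theorem}
Fix integers $1\le n<d$. For $V\in G(d,n)$, let $\pi_V$ be the orthogonal projection to $V$. A \emph{Lipschitz graph over $V$} is a set $\Gamma=\{v+F(v):v\in V\}$, where $F:V\to V^\perp$ is Lipschitz, and we put $\lip(\Gamma)=\lip(F)$. For a Borel set $E\subset\R^d$ we write
\begin{equation*}
\Fav(E)=\int_{G(d,n)}\HH(\pi_V(E))\,dV .
\end{equation*}

\begin{theoremalph}[\cite{Bes39,Fed47}]\label{thm:BF}
Let $E\subset\R^d$ be a Borel set with $\HH(E)<\infty$ and $\Fav(E)>0$. Then $\HH(E\cap\Gamma)>0$ for some $n$-dimensional Lipschitz graph $\Gamma$.
\end{theoremalph}

One may try to improve Theorem \ref{thm:BF} in two ways. The first is to estimate $\lip(\Gamma)$ and $\HH(E\cap\Gamma)$. David and Semmes asked for such estimates \cite[p.~29]{DS93a}, and D\k{a}browski obtained them for AD-regular sets in the plane \cite{Dab24}. The second is to use fewer planes: $G(d,n)$ has dimension $n(d-n)$, whereas one parameter is known to suffice for questions about Hausdorff dimension. In this article we make both improvements at once.

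\subsection{Restricted families of projections}
\begin{definition}
A curve $\gamma\in C^{d-1}([0,1],\R^d)$ is \emph{non-degenerate} if $\gamma(\theta),\gamma'(\theta),\dots,\gamma^{(d-1)}(\theta)$ are linearly independent for every $\theta$. We set
\begin{equation*}
V_\theta=\spn\big(\gamma(\theta),\dots,\gamma^{(n-1)}(\theta)\big),\qquad \pi_\theta=\pi_{V_\theta}.
\end{equation*}
\end{definition}

For $d=3$ these are the families of lines and planes introduced by F\"assler and Orponen \cite{FO14}. The analogue of Marstrand's theorem for them is now known in all dimensions.

\begin{theoremalph}[\cite{GGW24,JO26}]\label{thm:GGW}
Let $\gamma$ be smooth and non-degenerate, and let $E\subset\R^d$ be a Borel set. Then $\dim_H\pi_\theta(E)=\min(n,\dim_HE)$ for a.e.\ $\theta$. If $\dim_HE>n$, then $\HH(\pi_\theta(E))>0$ for a.e.\ $\theta$.
\end{theoremalph}

Theorem \ref{thm:GGW} does not decide whether $\HH(\pi_\theta(E))>0$ when $E$ has finite $\HH$-measure. There one expects rectifiability to matter.

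\subsection{Quantifying the projection theorem along a curve}
\begin{definition}
A compact set $E\subset\R^d$ with $\diam(E)>0$ is \emph{lower regular with constant $C_0\ge1$} if $\HH(E)\le C_0\diam(E)^n$ and
\begin{equation*}
\HH(E\cap B(x,r))\ge C_0^{-1}r^n\qquad\text{for } x\in E,\ 0<r\le\diam(E).
\end{equation*}
It is \emph{AD-regular} if, in addition, $\HH(E\cap B(x,r))\le C_0r^n$ for these $x,r$.
\end{definition}

The following is the David--Semmes problem for restricted projections.

\begin{question}\label{q:main}
Suppose that $E\subset\R^d$ is AD-regular and
\begin{equation*}
\int_0^1\HH(\pi_\theta(E))\,d\theta\ge s\diam(E)^n .
\end{equation*}
Is there a Lipschitz graph $\Gamma$ with $\lip(\Gamma)\lesssim1$ and $\HH(E\cap\Gamma)\gtrsim\HH(E)$, where the constants depend only on $s,C_0,\gamma$?
\end{question}

We show that the answer is yes. Lebesgue measure on $[0,1]$ may even be replaced by a very sparse measure.

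\begin{definition}
A Borel probability measure $\nu$ on $[0,1]$ is \emph{$(A,\alpha)$-uniformly perfect}, where $A\ge1$ and $\alpha>0$, if
\begin{equation}\label{eq:perfect}
\nu(B(\theta,\tau r))\le A\tau^\alpha\nu(B(\theta,r))\qquad\text{for }\theta\in\spt\nu,\ 0<\tau,r\le1 .
\end{equation}
\end{definition}
Examples are Lebesgue measure and Ahlfors regular measures of any positive dimension. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\gamma$ be a non-degenerate curve, let $\nu$ be $(A,\alpha)$-uniformly perfect, and let $C_0\ge1$, $\ve\in(0,1)$. There is an integer $K=K(\ve,C_0,\gamma,A,\alpha)$ with the following property.

If $E\subset\R^d$ is lower regular with constant $C_0$, then for every $\theta\in[0,1]$ outside a set of $\nu$-measure at most $\ve$ there are Lipschitz graphs $\Gamma_1,\dots,\Gamma_K$ over $V_\theta$, with $\lip(\Gamma_i)\le K$, such that
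\begin{equation*}
\HH\big(\pi_\theta(E\setminus(\Gamma_1\cup\dots\cup\Gamma_K))\big)\le\ve\diam(E)^n .
\end{equation*}
\end{theorem}

\begin{cor}\label{cor:piece}
Let $\gamma,\nu,E$ be as above, let $s\in(0,1)$, and suppose that
\begin{equation*}
\int\HH(\pi_\theta(E))\,d\nu(\theta)\ge s\diam(E)^n .
\end{equation*}
Then there is a Lipschitz graph $\Gamma$ over some $V_\theta$ with $\lip(\Gamma)\lesssim1$ and $\HH(E\cap\Gamma)\gtrsim\HH(E)$. The constants depend only on $s,C_0,\gamma,A,\alpha$.
\end{cor}
\begin{proof}
Assume that $\diam(E)=1$. Since $\HH(\pi_\theta(E))\le C_0$, the parameters with $\HH(\pi_\theta(E))\ge s/2$ have $\nu$-measure at least $s/(2C_0)$. So Theorem \ref{thm:main} with $\ve=s/(4C_0)$ applies to one of them. Projections do not increase $\HH$, and hence $\HH(E\cap\Gamma_i)\ge s/(4K)$ for some $i$.
\end{proof}

\begin{remark}
Non-degeneracy cannot be omitted. Suppose that all the planes $V_\theta$ lie in a hyperplane $P$. Take a four-corner Cantor set in the plane spanned by $P^\perp$ and a line $\ell\subset V_0$, rotated so that it projects onto an interval in $\ell$. Its product with a cube in $V_0\cap\ell^\perp$ is AD-regular and purely $n$-unrectifiable, and it has large projections for all small $\theta$.

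Lower regularity cannot be omitted either, already for $d=2$; see \cite[Proposition 6.1]{CDOV24}.
\end{remark}

\subsection{Comparison with results of D\k{a}browski, Martikainen, and Orponen}
Our method grew out of the proof of the first of the next two theorems.

\begin{theoremalph}[\cite{Dab22}]\label{thm:Dab22}
Let $E\subset\R^2$ be AD-regular with constant $C_0$. Suppose that the projections of $\mathcal{H}^1|_E$ have densities bounded by $M$ for a set of directions of measure at least $s$. Then $\mathcal{H}^1(E\cap\Gamma)\gtrsim\mathcal{H}^1(E)$ for a Lipschitz graph $\Gamma$ with $\lip(\Gamma)\lesssim1$. The constants depend on $s,C_0,M$.
\end{theoremalph}

\begin{theoremalph}[\cite{Dab24}]\label{thm:Dab24}
The same conclusion, with constants depending on $s$ and $C_0$, holds if one assumes only $\Fav(E)\ge s\diam(E)$.
\end{theoremalph}

Theorem \ref{thm:Dab24} answers Question \ref{q:main} for $d=2$, where a curve of directions is an open subset of the Grassmannian. Its extension to higher dimensions is suggested, but not carried out, in \cite{Dab24}.

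For $d\ge3$, Martikainen and Orponen \cite{MO18} found a big piece of a Lipschitz graph assuming $L^2$ bounds for projections over a ball in $G(d,n)$. Orponen \cite{Orp21} did so assuming large projections over a ball in $G(d,n)$ at every scale and location. Neither result applies to a curve in $G(d,n)$.

Theorem \ref{thm:main} uses one parameter and one scale, and it assumes no upper regularity. It is weaker than \cite{Dab24} in one respect: a step of our proof is a compactness argument, so we give no explicit bound for $K$.

\subsection{Related results}
The three-dimensional cases of Theorem \ref{thm:GGW} are due to \cite{KOV25,PYZ22,GGGHMW22,Har24}. Marstrand-type theorems for uniformly perfect measures on directions were recently proved in \cite{CSWZ26}.

Theorem \ref{thm:BF} was extended to transversal families of projections in \cite{HJJL12}, see also \cite{Hov14}, and to measures in \cite{Tas25}. For $d\ge3$ the family $(\pi_\theta)$ is not transversal.

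\subsection{Favard measure and unions of curves}
We record two consequences, both for the moment curve $\gamma(\theta)=(1,\theta,\dots,\theta^{d-1})$ and Lebesgue measure $\nu$.

First, $\Fav(E)$ is the average of $\int_0^1\HH(\pi_\theta(gE))\,d\theta$ over $g\in O(d)$. Applying Corollary \ref{cor:piece} to a suitable $gE$, we see that Theorem \ref{thm:Dab24} holds for all $1\le n<d$ and all lower regular sets with $\Fav(E)\ge s\diam(E)^n$.

Second, identify $\R^d$ with the space of polynomials of degree less than $d$. Fubini's theorem turns Corollary \ref{cor:piece} into the following statement.

\begin{cor}
Let $E$ be a lower regular set of polynomials with $\diam(E)=1$. Suppose that the union of the curves
\begin{equation*}
\{(\theta,P(\theta),\dots,P^{(n-1)}(\theta)):\theta\in[0,1]\},\qquad P\in E,
\end{equation*}
has $(n+1)$-dimensional measure at least $s$. Then $\HH(E\cap\Gamma)\gtrsim_{s,C_0,d}1$ for a Lipschitz graph $\Gamma$ with $\lip(\Gamma)\lesssim_{s,C_0,d}1$.
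\end{cor}

\subsection{Plan of the article}
Section \ref{sec:sketch} outlines the argument, and Section \ref{sec:prel} fixes notation and parameters. In Section \ref{sec:mainprop} we state the main proposition and deduce Theorem \ref{thm:main} from it. In Section \ref{sec:gaps} we state the key geometric lemma and use it to exclude gaps in projections. The main proposition is proved in Section \ref{sec:counting}, and the key geometric lemma in Section \ref{sec:key}. Appendix \ref{sec:appendix} contains a standard martingale estimate.

\section{Sketch of the proof}\label{sec:sketch}
Let $\mu=\HH|_E$, and call the preimage under $\pi_\theta$ of a ball of radius $w$ a \emph{tube} of width $w$. For most $t\in V_\theta$ the maximal function of $\pi_\theta\mu$ at $t$ is bounded. By lower regularity, every tube centred at such $t$ meets $E$ in boundedly many balls of its own width.

Suppose for a moment that projections of small balls of $E$ have no gaps. Let $x\in E$ lie over $t$, and assume that a narrow cone around $x+V_\theta^\perp$ meets $E$ at distance $r$ from $x$. We can then walk along $E$ into an arbitrarily thin tube over $t$, while staying at distance about $r$ from $x$. The tube has room for boundedly many such points, so the cone meets $E$ at boundedly many scales. This is enough to find Lipschitz graphs.

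At most scales $\pi_\theta\mu$ is nearly a multiple of Lebesgue measure, so the projection of the \emph{whole} set has few gaps. However, a gap in the projection of one ball may be filled by a distant part of $E$ in the same tube. This really happens for special directions of the four-corner Cantor set. To exclude it we must vary $\theta$, and we control only an irregular set of parameters.

When $\theta$ moves in a very short interval, the most distant parts of $E$ in the tube slide across it, and the nearer parts stay still. If the sum of their projections remains constant, then the projection of the nearer parts must itself be invariant in the direction of sliding. We may then forget the distant parts and repeat the argument on a much longer interval. Each step discards at least one part, so after boundedly many steps only the original ball is left. This is the key geometric lemma, Lemma \ref{lem:key}.

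Along a curve there is only one direction of sliding, and so the lemma excludes gaps in only one of $n$ directions. We recover the others from non-degeneracy, by combining $n$ nearby parameters.

Several ingredients are borrowed. From \cite{Dab22} we take the overall scheme: bounded projections control the mass of long rectangles, a count inside a rectangle is played against gaps in the projection, and information is propagated from an irregular set of directions to longer and longer intervals. There the number of steps is bounded by growth of measure, and here by the number of parts in a tube. The passage from large projections to maximal function bounds is as in \cite{Dab24}. The reduction to counting scales at which a cone meets $E$ is from \cite{MO18}, and the final covering is a random version of Jones' coding argument \cite{Jon88,DS93b}. Lemma \ref{lem:exp} is a soft relative of the Tur\'an--Nazarov inequality \cite{Naz93}.

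\section{Preliminaries}\label{sec:prel}
\subsection{Notation}
Balls $B(x,r)$ are closed. On $\R^n$ we use the norm $\|t\|=\max_{0\le l\le n-1}|t_l|$ and the cubes $Q(t,r)=\{t':\|t'-t\|\le r\}$. We denote Lebesgue measure by $|\cdot|$, and we set $e=(0,\dots,0,1)\in\R^n$. For an interval $J$, the concentric interval of triple length is $3J$.

For $v\in\R^d$ put $f_v(\theta)=v\cdot\gamma(\theta)$ and
\begin{equation*}
\Pi_\theta v=\big(f_v(\theta),f_v'(\theta),\dots,f_v^{(n-1)}(\theta)\big)\in\R^n .
\end{equation*}
Then $\|\Pi_\theta v\|\sim|\pi_\theta v|$, and $|\Pi_\theta(S)|\sim\HH(\pi_\theta(S))$ for $S\subset\R^d$. By non-degeneracy there is $L=L(\gamma)\ge1$ such that
\begin{equation}\label{eq:L}
L^{-1}|v|\le\max_{0\le l\le d-1}|f_v^{(l)}(\theta)|\le L|v|\qquad\text{for all }v,\theta .
\end{equation}

Theorem \ref{thm:main} is invariant under dilations. From now on $E$ is lower regular with constant $C_0$, and $\diam(E)=1$. We write $\mu=\HH|_E$, and $\mu_\theta$ for the image of $\mu$ under $\Pi_\theta$.

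\subsection{Constants and parameters}
All constants may depend on $C_0,\gamma,A,\alpha$, and none depends on $E$. The main parameters are chosen in the following order.
\begin{itemize}
\item $\ve_0\in(0,1)$ is the accuracy in Proposition \ref{prop:main}.
\item $M=M(\ve_0)\ge1$ is so large that, by the Hardy--Littlewood inequality, for every $\theta$
\begin{equation}\label{eq:HL}
\Big|\Big\{t:\sup_{\rho>0}\frac{\mu_\theta(Q(t,\rho))}{|Q(t,\rho)|}>M\Big\}\Big|\le\frac{\ve_0}{3}.
\end{equation}
\item $H=(4L+4)^nM$ and $N=\lceil C_0(H+1)(2L+2)^n\rceil$.
\item $\eta=\ve_0/(18(4L+2)^nC_0^2)$.
\item $\delta$, $\Lambda$ and $C_1$ are given by Lemma \ref{lem:nogap}. Until then, $\delta$ and $\Lambda$ are free parameters.
\item $N_1$, $k_0$ and $\kappa$ are chosen in Section \ref{sec:counting}.
\end{itemize}

\subsection{Useful results on tubes and projections}
\begin{lemma}\label{lem:count}
Let $0<\rho\le1$, and suppose that $\mu_\theta(Q)\le(H+1)|Q|$ for $Q=Q(t,(L+1)\rho)$. Then there are at most $N$ points $y\in E$ with $\|\Pi_\theta y-t\|\le\rho$ and with mutual distances greater than $2\rho$.
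\end{lemma}
\begin{proof}
The balls $B(y,\rho)$ are disjoint, each has $\mu$-measure at least $C_0^{-1}\rho^n$, and $\Pi_\theta$ maps them into $Q$.
\end{proof}

\begin{definition}
Let $\sigma$ be a finite measure on $\R^n$, $t\in\R^n$, $w>0$ and $\Lambda\ge1$.
\begin{enumerate}
\item $\sigma$ is \emph{controlled} at $(t,w)$ if $\sigma(Q(t,\rho))\le2^{-n}H|Q(t,\rho)|$ for all $\rho\ge w$.
\item $\sigma$ is \emph{$\Lambda$-flat} at $(t,w)$ if there is $c\in[0,H]$ such that
\begin{equation*}
\Big|\frac{\sigma(Q)}{|Q|}-c\Big|\le\frac1\Lambda\quad\text{for all }Q=Q(t',\rho)\subset Q(t,\Lambda w)\text{ with }\rho\ge w/\Lambda .
\end{equation*}
\end{enumerate}
For $y\in E$, we say that $\theta$ is controlled, or $\Lambda$-flat, at $(y,w)$ if $\mu_\theta$ has this property at $(\Pi_\theta y,w)$.
\end{definition}
Both properties define Borel sets of $\theta$, since $\mu_\theta(Q(t,\rho))$ is upper semicontinuous in $(\theta,t,\rho)$.

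\begin{remark}\label{rem:inherit}
Flatness passes to nearby points and scales. Let $\Lambda,R\ge1$, and suppose that $\theta$ is $\Lambda'$-flat at $(y,w)$ with $\Lambda'\ge(L+\Lambda)R$. Then $\theta$ is $\Lambda$-flat at $(y',w')$ whenever $|y'-y|\le Rw$ and $w/R\le w'\le Rw$.
\end{remark}

The next lemma says that controlled measures are flat at most scales. It is proved in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:carleson}
Let $\sigma$ be a finite measure on $\R^n$, and let $\Lambda\ge1$. For $k\in\Z$, let $Z_k$ be the union of the cubes $Q(t,\Lambda2^{-k})$ over all $t$ such that $\sigma$ is controlled but not $\Lambda$-flat at $(t,2^{-k})$. Then
\begin{equation*}
\sum_k\sigma(Z_k)\lesssim_{H,\Lambda}\sigma(\R^n).
\end{equation*}
\end{lemma}

\section{Main proposition and proof of Theorem \ref{thm:main}}\label{sec:mainprop}
For $x\in E$ and $\kappa>0$, let $\Hit(x,\theta,\kappa)$ be the set of integers $i\ge0$ for which some $y\in E$ satisfies
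\begin{equation*}
2^{-i-1}<|y-x|\le2^{-i}\qquad\text{and}\qquad\|\Pi_\theta(y-x)\|\le\kappa|y-x| .
\end{equation*}

\begin{prop}\label{prop:main}
For every $\ve_0\in(0,1)$ there are $\kappa\in(0,1)$ and $N_*<\infty$, independent of $E$, and a Borel set $X\subset[0,1]\times\R^n$ with $(\nu\times\mathcal{L}^n)(X)\le\ve_0$, such that
\begin{equation*}
\#\Hit(x,\theta,\kappa)\le N_*\qquad\text{whenever }x\in E\text{ and }(\theta,\Pi_\theta x)\notin X .
\end{equation*}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:main} with $\ve_0=c_0\ve^2$, where $c_0=c_0(\gamma)$ is small. By Chebyshev's inequality, the section $X_\theta$ has measure at most $c_0\ve$ for all $\theta$ outside a set of $\nu$-measure $\ve$. Fix such $\theta$, and put
\begin{equation*}
E_1=\{x\in E:\Pi_\theta x\notin X_\theta\}.
\end{equation*}
If $c_0$ is small enough, then $\HH(\pi_\theta(E\setminus E_1))\le\ve/2$. It remains to cover most of $E_1$ by graphs.

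Choose $i_0$ with $\sqrt d\,2^{-i_0}\le\kappa/(16L)$. For $i\ge0$, let $\cQ_i$ be the half-open dyadic cubes in $\R^d$ of side length $2^{-i-i_0}$. Call $S\in\cQ_i$ \emph{active} if $i\in\Hit(x,\theta,\kappa/4)$ for some $x\in S\cap E$. If $y$ is a point witnessing this and $x'\in S\cap E$, then
\begin{equation*}
\tfrac7{16}2^{-i}\le|y-x'|\le2^{-i+1}\qquad\text{and}\qquad\|\Pi_\theta(y-x')\|\le\tfrac5{16}\kappa2^{-i}.
\end{equation*}
So $\Hit(x',\theta,\kappa)$ contains one of $i-1,i,i+1$. It follows that each point of $E_1$ lies in at most $3N_*$ active cubes.

Colour the cubes of $\bigcup_i\cQ_i$ black or white, independently and with equal probabilities. We \emph{keep} $x\in E_1$ if, for every $i$ and every active $S\in\cQ_i$ containing $x$, the cube $S$ is black and all other cubes of $\cQ_i$ within distance $2^{-i}$ of $S$ are white. This prescribes the colours of boundedly many cubes. Thus each $x\in E_1$ is kept with probability at least $p=p(d,i_0,N_*)>0$.

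Any two distinct kept points satisfy
\begin{equation}\label{eq:cone}
\|\Pi_\theta(x-y)\|>\frac\kappa4|x-y| .
\end{equation}
Otherwise, take $i$ with $2^{-i-1}<|x-y|\le2^{-i}$. The cubes of $\cQ_i$ containing $x$ and $y$ are distinct, active, and within distance $2^{-i}$ of each other. Each would have to be both black and white.

By \eqref{eq:cone} and Lipschitz extension, the kept points lie on a Lipschitz graph over $V_\theta$ with constant $\lesssim\kappa^{-1}$. Repeat the colouring $K$ times independently. The expected $\mu$-measure of the points of $E_1$ that are never kept is at most $C_0(1-p)^K$. For large $K$ this is at most $\ve/2$, and $K$ also exceeds the Lipschitz constants. Some outcome therefore gives the required graphs.
\end{proof}

\section{Excluding gaps in projections}\label{sec:gaps}
\subsection{Ladders and the key geometric lemma}
We use the following substitute for an interval of directions.

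\begin{definition}
Let $\tau,\delta\in(0,1)$. Sets $[0,1]\supset G_0\supset G_1\supset\dots\supset G_N$ form a \emph{$(\tau,\delta)$-ladder} if, for all $k<N$, $\theta\in G_{k+1}$ and $0<r\le\delta$, there is $\theta'\in G_k$ with $\tau r\le|\theta-\theta'|\le r$.
\end{definition}

\begin{lemma}[Key geometric lemma]\label{lem:key}
For all $\tau,\delta,\beta\in(0,1)$ there is $\Lambda\ge1$ such that the following holds. Let $G_0\supset\dots\supset G_N$ be a $(\tau,\delta)$-ladder, let $y\in E$, and let $0<w\le1/\Lambda$. Suppose that every $\theta\in G_0$ is $\Lambda$-flat at $(y,w)$.

Then for every $\theta\in G_N$ and $s\in\{-w,w\}$ there is $y'\in E$ with
\begin{equation*}
|y'-y|\le\Lambda w\qquad\text{and}\qquad\|\Pi_\theta(y'-y)-se\|\le\beta w .
\end{equation*}
\end{lemma}

The proof is postponed to Section \ref{sec:key}. The bound $|y'-y|\le\Lambda w$ deteriorates as $\beta\to0$, and we first replace it by a bound independent of $\beta$. This is the count inside a rectangle from \cite[Section 9]{Dab22}.

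\begin{lemma}\label{lem:slide}
For all $\tau,\delta,\beta\in(0,1)$ there is $\Lambda\ge1$ such that, under the assumptions of Lemma \ref{lem:key}, for every $\theta\in G_N$ and $s\in[-w,w]$ there is $y'\in E$ with
\begin{equation*}
|y'-y|\le5Nw\qquad\text{and}\qquad\|\Pi_\theta(y'-y)-se\|\le\beta w .
\end{equation*}
\end{lemma}
\begin{proof}
Let $\Lambda_1$ be given by Lemma \ref{lem:key} for $\tau,\delta,\beta/2$. Put $w'=\beta w/(2\Lambda_1)$ and $q=\lfloor|s|/w'\rfloor$. If $\Lambda$ is large, then by Remark \ref{rem:inherit} that lemma applies at scale $w'$ at every point of $E\cap B(y,\Lambda_1w)$. Starting from $y_0=y$, we obtain $y_1,\dots,y_q\in E$ with
\begin{equation*}
|y_{i+1}-y_i|\le\Lambda_1w'<w,\qquad\|\Pi_\theta(y_{i+1}-y_i)-\operatorname{sgn}(s)w'e\|\le\beta w'/2 .
\end{equation*}
These points stay in $B(y,\Lambda_1w)$ because $qw'\le w$. Summing the errors gives
\begin{equation*}
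\|\Pi_\theta(y_q-y)-se\|\le\beta w/2+w'\le\beta w ,
\end{equation*}
and also $\|\Pi_\theta(y_i-y)\|\le2w$ for all $i$.

Suppose that $|y_q-y|>5Nw$. For each $l=0,\dots,N$, take the first $y_i$ with $|y_i-y|\ge5lw$. It satisfies $|y_i-y|<(5l+1)w$, so these $N+1$ points have mutual distances greater than $4w$. This contradicts Lemma \ref{lem:count} with $t=\Pi_\theta y$ and $\rho=2w$, whose assumption follows from flatness. So we may take $y'=y_q$.
\end{proof}

\subsection{Moving in all directions}
For $\delta\in(0,1)$ and $t\in\R^n$ put
\begin{equation*}
D_\delta t=(\delta^{\,l-n+1}t_l)_{l=0}^{n-1},\qquad\|t\|_\delta=\|D_\delta t\| .
\end{equation*}
Note that $\|t\|\le\|t\|_\delta\le\delta^{1-n}\|t\|$.

\begin{lemma}\label{lem:nogap}
There are $\delta\in(0,1)$ with $1/\delta\in\Z$, $\Lambda\ge L$, and $C_1\ge1$ such that the following holds. Let $J\subset[0,1]$ be an interval of length $\delta$ with $\nu(3J)>0$, let $y\in E$, and let $0<w\le1/\Lambda$. Suppose that
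\begin{equation}\label{eq:manyflat}
\nu(\{\theta\in J:\theta\text{ is $\Lambda$-flat at }(y,w)\})\ge\eta\,\nu(3J).
\end{equation}
Then for every $\theta_0\in J$ and every $t\in\R^n$ with $\|t-\Pi_{\theta_0}y\|_\delta\le w$ there is $y'\in E$ with
\begin{equation*}
|y'-y|\le C_1w\qquad\text{and}\qquad\|t-\Pi_{\theta_0}y'\|_\delta\le w/2 .
\end{equation*}
\end{lemma}
\begin{proof}
We first build a ladder. The constants $\tau,c,C_2$ below do not depend on $\delta$.

Let $G_0$ be the part of the set in \eqref{eq:manyflat} that lies in $\spt\nu$. Put $\eta'=\eta/(4N)$, and define
\begin{equation*}
G_{k+1}=\{\theta\in G_k:\nu(G_k\cap B(\theta,r))\ge\eta'\nu(B(\theta,r))\text{ for all }0<r\le\delta\}.
\end{equation*}
By the Besicovitch covering theorem on the line, $G_k\setminus G_{k+1}$ is covered, with overlap at most $2$, by intervals in $3J$ for which this inequality fails. Hence $\nu(G_k\setminus G_{k+1})\le2\eta'\nu(3J)$, and
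\begin{equation*}
\nu(G_N)\ge\tfrac12\eta\,\nu(3J).
\end{equation*}
Choose $\tau\in(0,1)$ with $A\tau^\alpha<\eta'$. By \eqref{eq:perfect}, if $\theta\in G_{k+1}$ and $r\le\delta$, then $G_k$ meets $B(\theta,r)\setminus B(\theta,\tau r)$. So we have a $(\tau,\delta)$-ladder.

Choose $c\in(0,1)$ with $nAc^\alpha<\eta/2$. By \eqref{eq:perfect}, $n$ intervals of radius $c\delta$ centred in $G_N$ cannot cover $G_N$. Thus there are $\theta_1,\dots,\theta_n\in G_N$ with mutual distances at least $c\delta$. Put
\begin{equation*}
\zeta_i=\frac{\theta_0-\theta_i}{\delta}\in[-1,1],\qquad u_i=\Big(\frac{\zeta_i^{\,n-1-l}}{(n-1-l)!}\Big)_{l=0}^{n-1}\in\R^n .
\end{equation*}
By the Vandermonde formula, there is $C_2=C_2(c,n)\ge1$ such that every $b\in\R^n$ can be written as $\sum_is_iu_i$ with $|s_i|\le C_2\|b\|$. We apply this to $b=D_\delta(t-\Pi_{\theta_0}y)$, so that $|s_i|\le w_1:=C_2w$.

Now fix $\delta$, and then $\beta$, so that $1/\delta\in\Z$ and
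\begin{equation}\label{eq:choice}
5nNLC_2\,\delta\le\tfrac14,\qquad n^2C_2\,\delta^{1-n}\beta\le\tfrac14 .
\end{equation}
If $\Lambda$ is large, then by Remark \ref{rem:inherit} we may use Lemma \ref{lem:slide} at scale $w_1$ at every point of $E\cap B(y,5nNw_1)$. We use it successively with $\theta_1,\dots,\theta_n$. This gives points $y=y_0,y_1,\dots,y_n\in E$ whose differences $z_i=y_i-y_{i-1}$ satisfy
\begin{equation*}
|z_i|\le5Nw_1,\qquad\|\Pi_{\theta_i}z_i-s_ie\|\le\beta w_1 .
\end{equation*}
For $0\le l\le n-1$, Taylor's formula and \eqref{eq:L} give
\begin{equation*}
\Big|f_{z_i}^{(l)}(\theta_0)-\sum_{q=l}^{n-1}f_{z_i}^{(q)}(\theta_i)\frac{(\delta\zeta_i)^{q-l}}{(q-l)!}\Big|\le L|z_i|\,\delta^{n-l}.
\end{equation*}
Multiplying by $\delta^{l-n+1}$, we get
\begin{equation*}
\|D_\delta\Pi_{\theta_0}z_i-s_iu_i\|\le(5NL\delta+n\delta^{1-n}\beta)\,w_1 .
\end{equation*}
Summing over $i$ and using \eqref{eq:choice} yields $\|\Pi_{\theta_0}y_n-t\|_\delta\le w/2$. We take $y'=y_n$ and $C_1=5nNC_2$.
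\end{proof}

\section{Counting the scales at which a cone is hit}\label{sec:counting}
In this section we prove Proposition \ref{prop:main}. Let $\delta,\Lambda,C_1$ be given by Lemma \ref{lem:nogap}, and partition $[0,1]$ into intervals $J$ of length $\delta$. Since $\nu$ has no atoms, $\sum_J\nu(3J)\le3$.

\subsection{The exceptional set}
Let $X_0$ be the union of the sets $J\times\R^n$ with $\nu(3J)=0$; it is null. Let $X_1$ consist of the pairs $(\theta,t)$ with $t$ in the set from \eqref{eq:HL}. It has measure at most $\ve_0/3$.

Fix $J$ with $\nu(3J)>0$. For $y\in E$ and $w=2^{-k}$, $k\ge0$, put
\begin{equation*}
\cA(y,w)=\{\theta\in J:\theta\text{ is controlled at }(y,w)\}.
\end{equation*}
We call $(y,w)$ \emph{poor} if $\nu(\cA(y,w))<2\eta\,\nu(3J)$. We call it \emph{rough} if
\begin{equation*}
\nu(\{\theta\in\cA(y,w):\theta\text{ is not $\Lambda$-flat at }(y,w)\})\ge\eta\,\nu(3J).
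\end{equation*}
A pair that is neither poor nor rough satisfies \eqref{eq:manyflat}.

\begin{lemma}\label{lem:poor}
There is a Borel set $X_2(J)\subset J\times\R^n$ of measure at most $\ve_0\nu(3J)/9$ with the following property. If $\theta\in J$ and $(\theta,t)\notin X_1\cup X_2(J)$, then no poor pair $(y,w)$ satisfies $\|\Pi_\theta y-t\|\le w$.
\end{lemma}
\begin{proof}
Going through the radii in decreasing order, select poor pairs $(y_i,w_i)$ with disjoint balls $B(y_i,w_i)$, such that the ball of every poor pair meets a selected ball of at least the same radius. By lower regularity, $\sum_iw_i^n\le C_0^2$. Put
\begin{equation*}
X_2(J)=\bigcup_i\{(\theta,t):\theta\in\cA(y_i,w_i),\ \|t-\Pi_\theta y_i\|\le(2L+1)w_i\}.
\end{equation*}
Its measure is at most $2\eta\,\nu(3J)(4L+2)^nC_0^2=\ve_0\nu(3J)/9$.

Suppose that $\theta\in J$, $(\theta,t)\notin X_1$, and $\|\Pi_\theta y-t\|\le w$ for a poor pair $(y,w)$. Take $i$ with $w_i\ge w$ and $|y-y_i|\le2w_i$. Then $\|t-\Pi_\theta y_i\|\le(2L+1)w_i$. For $\rho\ge w_i$ we get
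\begin{equation*}
\mu_\theta(Q(\Pi_\theta y_i,\rho))\le\mu_\theta(Q(t,(2L+2)\rho))\le2^{-n}H|Q(t,\rho)| .
\end{equation*}
Hence $\theta\in\cA(y_i,w_i)$, and $(\theta,t)\in X_2(J)$.
\end{proof}

\begin{lemma}\label{lem:rough}
There are a constant $N_1$, independent of $E$ and $J$, and a Borel set $X_3(J)\subset J\times\R^n$ of measure at most $\ve_0\nu(J)/3$ with the following property. If $\theta\in J$ and $(\theta,t)\notin X_3(J)$, then there are at most $N_1$ integers $k\ge0$ for which some rough pair $(y,2^{-k})$ satisfies $\|\Pi_\theta y-t\|\le2^{-k}$.
\end{lemma}
\begin{proof}
For each $k$, let $Y_k$ be a maximal set of points $y$ with $(y,2^{-k})$ rough and with mutual distances greater than $2^{1-k}$.

Fix $\theta\in J$, and let $Z_k$ be the sets of Lemma \ref{lem:carleson} for $\sigma=\mu_\theta$. If $\theta$ is controlled but not $\Lambda$-flat at $(y,2^{-k})$, then $\Pi_\theta$ maps $B(y,2^{-k})$ into $Z_k$, because $\Lambda\ge L$. These balls are disjoint for $y\in Y_k$. Therefore
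\begin{multline*}
\sum_k2^{-kn}\,\#\{y\in Y_k:\theta\text{ is controlled but not $\Lambda$-flat at }(y,2^{-k})\}\\
\le C_0\sum_k\mu_\theta(Z_k)\lesssim_{H,\Lambda}1 .
\end{multline*}
We integrate over $J$ with respect to $\nu$ and use the definition of roughness. This gives
\begin{equation}\label{eq:packing}
\sum_k2^{-kn}\,\#Y_k\lesssim_{H,\Lambda}\eta^{-1}.
\end{equation}

Let $m(\theta,t)$ be the number of $k$ such that $\|\Pi_\theta y-t\|\le(2L+1)2^{-k}$ for some $y\in Y_k$. By maximality of $Y_k$, it bounds the number of integers $k$ in the statement. By \eqref{eq:packing}, $\int m(\theta,t)\,dt\lesssim_{H,\Lambda}\eta^{-1}$ for every $\theta$. So we may take $X_3(J)=\{(\theta,t)\in J\times\R^n:m(\theta,t)>N_1\}$ with $N_1$ large.
\end{proof}

We define
\begin{equation*}
X=X_0\cup X_1\cup\bigcup_{J:\ \nu(3J)>0}\big(X_2(J)\cup X_3(J)\big).
\end{equation*}
Its measure is at most $\ve_0$.

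\subsection{Proof of Proposition \ref{prop:main}}
Choose an integer $k_0\ge4$ with $2^{k_0}\ge\max(8C_1,\Lambda)$, and put $\kappa=\delta^{n-1}2^{-k_0}$.

Let $x\in E$ and $t=\Pi_\theta x$, with $(\theta,t)\notin X$, and let $J$ be the interval containing $\theta$. Denote by $\mathcal{K}$ the set of integers $k$ counted in Lemma \ref{lem:rough}, so that $\#\mathcal{K}\le N_1$. Lemmas \ref{lem:poor} and \ref{lem:nogap} give the following.

\smallskip
\noindent$(\ast)$\quad\emph{If $k\ge k_0$, $k\notin\mathcal{K}$, and $y\in E$ satisfies $\|\Pi_\theta y-t\|_\delta\le2^{-k}$, then there is $y'\in E$ with $|y'-y|\le C_12^{-k}$ and $\|\Pi_\theta y'-t\|_\delta\le2^{-k-1}$.}
\smallskip

For $i\in\Hit(x,\theta,\kappa)$, let $k(i)$ be the least element of $\mathcal{K}\cup\{\infty\}$ that is at least $i+k_0$. Let $I$ be a finite subset of $\Hit(x,\theta,\kappa)$ on which $k(i)$ and the residue of $i$ modulo $4$ are both constant. We will show that $\#I\le N$. This proves the proposition with $N_*=4N(N_1+1)$.

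Put $k=k_0+\max I$, so that $i+k_0\le k\le k(i)$ for all $i\in I$. For $i\in I$ there is $y\in E$ with
\begin{equation*}
2^{-i-1}<|y-x|\le2^{-i}\qquad\text{and}\qquad\|\Pi_\theta y-t\|_\delta\le2^{-i-k_0}.
\end{equation*}
None of the integers $i+k_0,\dots,k-1$ lies in $\mathcal{K}$, so we may apply $(\ast)$ at each of them. The total displacement is at most $2C_12^{-i-k_0}\le2^{-i-2}$. We arrive at a point $y_i\in E$ with
\begin{equation*}
\|\Pi_\theta y_i-t\|\le2^{-k}\qquad\text{and}\qquad2^{-i-2}<|y_i-x|\le\tfrac54\,2^{-i}.
\end{equation*}
If $i<i'$ belong to $I$, then $i'\ge i+4$, and so
\begin{equation*}
|y_i-y_{i'}|>2^{-i-2}-\tfrac54\,2^{-i-4}>2^{-i-3}\ge2\cdot2^{-k}.
\end{equation*}
Since $(\theta,t)\notin X_1$, Lemma \ref{lem:count} applies with $\rho=2^{-k}$ and gives $\#I\le N$.\qed

\section{Proof of the key geometric lemma}\label{sec:key}
\subsection{Preliminaries}
Suppose that Lemma \ref{lem:key} fails for some $\tau,\delta,\beta$. Then there is a counterexample with $\Lambda=j$ for every positive integer $j$. We translate and dilate it so that $y=0$ and $w=1$. We obtain
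\begin{itemize}
\item compact sets $E_j\ni0$ such that $\mu_j=\HH|_{E_j}$ satisfies $\mu_j(B(x,r))\ge C_0^{-1}r^n$ for $x\in E_j$ and $r\le j$;
\item $(\tau,\delta)$-ladders $G_0^j\supset\dots\supset G_N^j$ such that, for each $\theta\in G_0^j$, the image of $\mu_j$ under $\Pi_\theta$ is $j$-flat at $(0,1)$;
\item $\theta^*_j\in G_N^j$ and $s_j^*\in\{-1,1\}$ such that
\begin{equation}\label{eq:contra}
\|\Pi_{\theta_j^*}z-s_j^*e\|>\beta\qquad\text{for all }z\in E_j\cap B(0,j).
\end{equation}
\end{itemize}

Fix a non-principal ultrafilter on the positive integers. Below, ``for most $j$'' means for all $j$ in a member of the ultrafilter. Limits and boundedness of sequences are understood in the same sense. Thus every sequence of non-negative numbers is either bounded, and then has a limit, or tends to infinity.

A \emph{direction} is a sequence $\theta=(\theta_j)$ with $\theta_j\in G_0^j$. We write $\theta\in G_k$ if $\theta_j\in G_k^j$ for most $j$. A function or measure on $\R^n$ is \emph{invariant} if it is unchanged by all translations parallel to $e$.

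\subsection{Clusters and their shadows}
Consider sequences $v=(v_j)$ with $v_j\in E_j$. Two of them are equivalent if $|v_j-v_j'|$ is bounded, and an equivalence class is a \emph{cluster}. The cluster of the zero sequence is denoted by $O$.

The cluster of $v$ is \emph{visible} in the direction $\theta$ if $\Pi_{\theta_j}v_j$ is bounded. At most $N$ clusters are visible in any direction. Indeed, representatives of $N+1$ visible clusters would satisfy $\|\Pi_{\theta_j}v_j\|\le\rho$ for some fixed $\rho$ and most $j$, while their mutual distances tend to infinity. By flatness, this contradicts the count in Lemma \ref{lem:count}.

Let $C$ be a visible cluster with representative $v$. By flatness, $\mu_j(B(v_j,R))$ is bounded for each $R$. So the translates of $\mu_j$ by $-v_j$ converge weakly to a Radon measure $\mu_v$. We define the \emph{shadow} $\rho_{C,\theta}$ as the image of $\mu_v$ under the map
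\begin{equation}\label{eq:shadow}
u\mapsto\lim\Pi_{\theta_j}v_j+\Pi_{\lim\theta_j}u .
\end{equation}
It does not depend on the representative.

\begin{lemma}\label{lem:total}
For every direction $\theta$, the shadows of the visible clusters add up to $c\,\mathcal{L}^n$ for some $c\in[0,H]$. In particular, each shadow is a bounded function.
\end{lemma}
\begin{proof}
Fix representatives of the visible clusters, and let $\varphi\in C_c(\R^n)$ be non-negative and supported in $Q(0,\rho)$. Choose $z_j\in E_j$ with $\|\Pi_{\theta_j}z_j\|\le\rho$ as far as possible from the $j$-th terms of the representatives. The cluster of $(z_j)$ is visible, so this distance is bounded, say by $R_0$.

Let $\chi\in C_c(\R^d)$ take values in $[0,1]$ and equal $1$ on $B(0,1)$. For $R>R_0$ and most $j$,
\begin{equation*}
\int\varphi(\Pi_{\theta_j}z)\,d\mu_j(z)=\sum_v\int\varphi(\Pi_{\theta_j}z)\,\chi\Big(\frac{z-v_j}{R}\Big)\,d\mu_j(z),
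\end{equation*}
where the sum is over the representatives. By flatness, the left side tends to $c\int\varphi$, with $c\in[0,H]$ independent of $\varphi$. Taking the limit in $j$ and then letting $R\to\infty$, the right side becomes $\sum_C\int\varphi\,d\rho_{C,\theta}$.
\end{proof}

\subsection{Sliding the clusters}
For $v\in\R^d$, $\theta\in[0,1]$ and $\lambda\ge1$ put
\begin{equation*}
\|v\|_{\theta,\lambda}=\max\Big(\|\Pi_\theta v\|,\ \max_{1\le i\le d-n}\lambda^{-i}\,|f_v^{(n-1+i)}(\theta)|\Big).
\end{equation*}
The unit ball of this norm is the long box adapted to an interval of directions of length $1/\lambda$. By \eqref{eq:L},
\begin{equation}\label{eq:normsize}
L^{-1}\lambda^{n-d}|v|\le\|v\|_{\theta,\lambda}\le L|v| .
\end{equation}
Let $\omega$ be the modulus of continuity of $\gamma^{(d-1)}$. For $0\le l\le d-1$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Big|f_v^{(l)}(\theta+h)-\sum_{i=0}^{d-1-l}f_v^{(l+i)}(\theta)\frac{h^i}{i!}\Big|\le\omega(|h|)\,|v|\,|h|^{d-1-l}.
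\end{equation}
From \eqref{eq:normsize} and \eqref{eq:taylor} we get
\begin{equation}\label{eq:stable}
\|v\|_{\theta',\lambda}\sim\|v\|_{\theta,\lambda}\qquad\text{if }|\theta-\theta'|\le1/\lambda .
\end{equation}

For a direction $\theta$ and a sequence $\lambda=(\lambda_j)$ with $\lambda_j\ge1$, let $\cC(\theta,\lambda)$ be the set of clusters for which $\|v_j\|_{\theta_j,\lambda_j}$ is bounded. This does not depend on the representative, and these clusters are visible. By \eqref{eq:normsize}, $\cC(\theta,1)=\{O\}$.

\begin{lemma}\label{lem:translate}
Let $\theta,\theta'$ be directions. Suppose that $\lambda_j\to\infty$ and $|\theta_j'-\theta_j|\le1/\lambda_j$ for most $j$, and put $s=\lim\lambda_j(\theta_j'-\theta_j)$. Then $\cC(\theta',\lambda)=\cC(\theta,\lambda)$. If $C$ belongs to this set and has representative $v$, then $\rho_{C,\theta'}$ is the translate of $\rho_{C,\theta}$ by $p_C(s)e$, where
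\begin{equation}\label{eq:poly}
p_C(s)=\sum_{i=1}^{d-n}\Big(\lim\lambda_j^{-i}f_{v_j}^{(n-1+i)}(\theta_j)\Big)\frac{s^i}{i!}.
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:stable}. For the second, use \eqref{eq:taylor} with $h=\theta_j'-\theta_j$ and $l\le n-1$. Since $|v_j|\lesssim\lambda_j^{d-n}$ and $d-1-l\ge d-n$, the remainder tends to zero.

If $l<n-1$, then the terms with $i\ge1$ are $O(1/\lambda_j)$. If $l=n-1$, they add up to $p_C(s)$ in the limit. Hence
\begin{equation*}
\lim\Pi_{\theta_j'}v_j=\lim\Pi_{\theta_j}v_j+p_C(s)e .
\end{equation*}
As $\lim\theta_j'=\lim\theta_j$, the claim follows from \eqref{eq:shadow}.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $p_1,\dots,p_q$ be distinct real polynomials vanishing at $0$, and let $F_1,\dots,F_q\in L^\infty(\R^n)$. Suppose that $\sum_iF_i(\,\cdot-p_i(s)e)$ is invariant for every $s$ in an infinite set $S\subset[-1,1]$. Then each $F_i$ is invariant.
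\end{lemma}
\begin{proof}
Fix $\varphi\in C_c^\infty(\R^n)$, and put $g_i(u)=(F_i*\varphi)(ue)$ for $u\in\R$. It suffices to show that these bounded functions are constant. By assumption, $\sum_ig_i(\,\cdot-p_i(s))$ is constant for $s\in S$. Hence
\begin{equation}\label{eq:system}
\sum_i\exp(-\mathrm{i}\xi p_i(s))\,\widehat{g_i}=0\qquad\text{as distributions on }\{\xi\ne0\}.
\end{equation}

Fix $\xi_0\ne0$. The differences of the $p_i$ are non-constant, so the entire functions $s\mapsto\exp(-\mathrm{i}\xi_0p_i(s))$ are linearly independent. Since $S$ has an accumulation point, their restrictions to $S$ are also linearly independent. Thus there are $s_1,\dots,s_q\in S$ such that the matrix $\big(\exp(-\mathrm{i}\xi p_i(s_l))\big)_{i,l}$ is invertible at $\xi=\xi_0$. It has a smooth inverse near $\xi_0$, and so \eqref{eq:system} shows that each $\widehat{g_i}$ vanishes near $\xi_0$.

It follows that $\widehat{g_i}$ is supported at the origin. So $g_i$ is a bounded polynomial, that is, a constant.
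\end{proof}

\subsection{Descending the ladder}
\begin{lemma}\label{lem:descent}
Let $0\le k\le N$. If $\theta\in G_k$ and $\#\cC(\theta,\lambda)\ge N-k$, then $\sum_{C\in\cC(\theta,\lambda)}\rho_{C,\theta}$ is invariant.
\end{lemma}
\begin{proof}
If $\cC(\theta,\lambda)$ contains all visible clusters, the claim follows from Lemma \ref{lem:total}. This covers the case $k=0$.

Assume the lemma for some $k<N$. Let $\theta\in G_{k+1}$ and $\#\cC(\theta,\lambda)\ge N-k-1$, and suppose that some visible cluster lies outside $\cC(\theta,\lambda)$. Fix representatives of all such clusters, and define
\begin{equation*}
\lambda_j'=\min_v\ \max\Big(1,\ \max_{1\le i\le d-n}|f_{v_j}^{(n-1+i)}(\theta_j)|^{1/i}\Big),
\end{equation*}
where $v$ ranges over these representatives. Since their clusters are visible and lie outside $\cC(\theta,\lambda)$, we have $\lambda_j'/\lambda_j\to\infty$. In particular, $\lambda_j'\to\infty$ and $\cC(\theta,\lambda)\subset\cC(\theta,\lambda')$. One representative attains the minimum for most $j$, and its cluster belongs to $\cC(\theta,\lambda')$. Therefore
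\begin{equation*}
\#\cC(\theta,\lambda')\ge N-k .
\end{equation*}

For $C\in\cC(\theta,\lambda')$, let $p_C$ be the polynomial \eqref{eq:poly} formed with $\lambda'$. If $C\in\cC(\theta,\lambda)$, then $p_C=0$, because $\lambda_j'/\lambda_j\to\infty$. Otherwise $p_C\ne0$, by the minimality of $\lambda_j'$.

Let $l\ge0$ be an integer. For most $j$ we have $1/\lambda_j'\le\delta$, and the ladder property provides $\theta_j'\in G_k^j$ with
\begin{equation*}
\tau^{2l+1}\le\lambda_j'\,|\theta_j'-\theta_j|\le\tau^{2l}.
\end{equation*}
This defines a direction $\theta'\in G_k$ and a number $s_l=\lim\lambda_j'(\theta_j'-\theta_j)$. The numbers $s_l\in[-1,1]$ are distinct. By Lemma \ref{lem:translate}, $\cC(\theta',\lambda')=\cC(\theta,\lambda')$, so the inductive hypothesis applies to $\theta'$ and $\lambda'$. It shows that
\begin{equation*}
\sum_{C\in\cC(\theta,\lambda')}\rho_{C,\theta}(\,\cdot-p_C(s_l)e)
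\end{equation*}
is invariant for every $l$. We group together the clusters with equal polynomials and apply Lemma \ref{lem:exp}. The group with $p_C=0$ is exactly $\cC(\theta,\lambda)$, and the claim follows.
\end{proof}

We can now finish the proof of Lemma \ref{lem:key}. Apply Lemma \ref{lem:descent} with $k=N$, $\theta=\theta^*$ and $\lambda=1$. It shows that $\rho_{O,\theta^*}$ is invariant.

This measure is the image of $\mu_\infty=\lim\mu_j$ under $\Pi_{\lim\theta_j^*}$. By lower regularity, $0\in\spt\mu_\infty$, so the origin lies in the support of $\rho_{O,\theta^*}$. By invariance, so does $s^*e$, where $s^*=\lim s_j^*$. Thus there is $u\in\spt\mu_\infty$ with
\begin{equation*}
\|\Pi_{\lim\theta_j^*}u-s^*e\|<\beta/2 .
\end{equation*}
There are points $z_j\in E_j$ with $\lim z_j=u$. For most $j$ they satisfy $|z_j|\le j$ and $\|\Pi_{\theta_j^*}z_j-s_j^*e\|<\beta$. This contradicts \eqref{eq:contra}.\qed

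\appendix
\section{Proof of Lemma \ref{lem:carleson}}\label{sec:appendix}
Write $\langle\sigma\rangle_P=\sigma(P)/|P|$. By the standard one-third trick, there are finitely many dyadic grids in $\R^n$ such that each cube $Q(t,\rho)$ is contained in a cube of one of them with side length $\sim\rho$.

Fix one grid. Let $\cS$ be the family of its cubes $S$ such that $S$ and all its ancestors have $\sigma$-average at most $H+1$. The dyadic martingale of $\sigma$, stopped on leaving $\cS$, is bounded by $2^n(H+1)$ and has integral $\sigma(\R^n)$. Orthogonality of its differences gives
\begin{equation}\label{eq:mart}
\sum_{S\in\cS}\ \sum_{S'\text{ child of }S}|\langle\sigma\rangle_{S'}-\langle\sigma\rangle_S|^2\,|S'|\le2^n(H+1)\,\sigma(\R^n).
\end{equation}

Suppose that $\sigma$ is controlled but not $\Lambda$-flat at $(t,w)$, where $w=2^{-k}$. Take a cube $P\supset Q(t,\Lambda w)$ from one of the grids, with side length $\sim\Lambda w$. A cube of side length $\ell\ge w$ containing $t$ lies in $Q(t,\ell)$. So $P$ and all its ancestors have average at most $H$. Put $c=\langle\sigma\rangle_P$.

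Let $l=l(n,H,\Lambda)$ be a large integer. Suppose that all descendants of $P$ of generation $l$ had averages within $1/(2\Lambda)$ of $c$. Any cube $Q(t',\rho)\subset Q(t,\Lambda w)$ with $\rho\ge w/\Lambda$ is approximated from inside and outside by unions of these descendants, with relative error $\lesssim\Lambda^22^{-l}$ in volume. For large $l$ this would make $\sigma$ $\Lambda$-flat at $(t,w)$.

Hence there is a chain of successive children $P=P_0\supset P_1\supset\dots\supset P_i$, with $i\le l$, in which $P_i$ is the first cube whose average differs from $c$ by more than $1/(2\Lambda)$. The cubes $P_0,\dots,P_{i-1}$ belong to $\cS$, and for some $h<i$
\begin{equation*}
|\langle\sigma\rangle_{P_{h+1}}-\langle\sigma\rangle_{P_h}|>\frac1{2\Lambda l}.
\end{equation*}
We have $|P|\le2^{nl}|P_{h+1}|$, and a given cube serves as $P_{h+1}$ for at most $l$ cubes $P$. By \eqref{eq:mart}, the distinct cubes $P$ obtained in this way satisfy
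\begin{equation*}
\sum_P|P|\lesssim_{H,\Lambda}\sigma(\R^n).
\end{equation*}
Finally, $Z_k$ is covered by the cubes $P$ obtained at scale $2^{-k}$. Each $P$ arises for boundedly many $k$, and $\sigma(P)\le H|P|$. This proves the lemma.\qed

\end{document}
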